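\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bL}{\bar\Lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Domains of attraction of BBM in every dimension]{Domains of attraction of branching Brownian motion in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a branching Brownian motion in $\R^d$ with drift, started from a locally finite point process, converges in law, and we identify the limit. The dimension, the drift and the initial process are arbitrary, and the offspring number $L\ge1$ only needs to satisfy $\E[L\log^2L]<\infty$. The criterion is the convergence of one explicit random measure. It shows that the extremal fixed points are in bijection with the finite measures on a spherical cap. For deterministic configurations it becomes a density condition at infinity. This extends the one-dimensional theorems of Chen, Garban and Shekhar and of Chen, Chowdhury, Shekhar and Zhu.
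\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context.}
In a branching Brownian motion (BBM) in $\R^d$, particles follow independent standard Brownian motions, and each is replaced at rate $\beta$ by a random number of children distributed as $L$. We assume throughout that
\begin{equation}\label{moment}
L\ge1,\qquad \E L>1,\qquad \E[L\log^2L]<\infty .
\end{equation}
We take $\beta=1/(\E L-1)$, so that the mean population at time $t$ is $e^t$. Let $\{\chi_k(t)\}_{k\le n(t)}$ be the positions at time $t$ when the process starts from one particle at the origin. Given $\lambda\in\R^d$ and a point process $\theta=\sum_i\delta_{x_i}$, we attach independent copies $\chi^i$ to the atoms and set
\[
\theta_t=\sum_i\sum_{k\le n^i(t)}\delta_{x_i+\chi^i_k(t)-\lambda t}.
\]
We ask for which $\theta$ this converges in law as $t\to\infty$, and to what.

For binary branching on the line the answer is known. At the critical drift $\lambda=\sqrt2$, the extremal process $\tilde\cE_\infty$ of \cite{ABBS,ABK} is a fixed point. Chen, Garban and Shekhar proved that every fixed point with a rightmost particle is a random shift of it \cite{CGS1}. They then proved \cite{CGS2} that, within a space of configurations with a rightmost particle and in a topology finer than the vague one, $\theta_t$ converges to $\tilde\cE_\infty$ if and only if
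\begin{equation}\label{CGS}
t^{-3/2}\int_{-\infty}^0(-x)e^{\sqrt2x-x^2/2t}\,\theta(dx)\overset{\P}{\longrightarrow}1 .
\end{equation}
They note that their results extend to the offspring laws of finite variance considered in \cite{ABK}. Recently Chen, Chowdhury, Shekhar and Zhu \cite{CCSZ} treated all locally finite $\theta$ on the line, all $\lambda\ge\sqrt2$ and vague convergence. Their criterion has three parts: lacunarity on the positive half-line, two tightness conditions, and a limit of the type \eqref{CGS}. Earlier, Kabluchko \cite{Kab} had constructed fixed points with exponential intensity in any dimension. On the line he classified those with locally finite intensity, for non-critical drift.

In this article we solve the problem in every dimension. Three new features appear when $d\ge2$.
\begin{enumerate}
\item Fixed points need not have a leading particle, so Bramson's estimates for one-sided test functions \cite{Bra} do not apply.
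\item When $|\lambda|>\sqrt2$, a continuum of exponential profiles can coexist in one fixed point, and some of them are critical.
\item A single initial particle can make a contribution of order one to the limit, so that a criterion of the form \eqref{CGS} is in general false.
\end{enumerate}

\subsection{Convergence and weights.}
A point process always means a random locally finite integer-valued measure. The measure $\theta_t$ may fail to be locally finite. Following \cite{CCSZ}, we write $\theta_t\Rightarrow\theta_\infty$ if $\theta_\infty$ is a point process and
\[
\E e^{-\ip f{\theta_t}}\to\E e^{-\ip f{\theta_\infty}}\qquad\text{for all }f\in C_c^+(\R^d),
\]
with $e^{-\infty}=0$. We call $\theta$ a \emph{fixed point} if $\E e^{-\ip f{\theta_t}}=\E e^{-\ip f\theta}$ for all such $f$ and all $t\ge0$.

Put $p=1+d/2$ and
\[
a(t,y)=t^{-p}e^{t-|y|^2/2t},\qquad h(q)=\frac q{\sqrt2}\log\Big(2+\frac1q\Big).
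\]
To an initial position $x$ we associate a \emph{weight} and a \emph{velocity},
\[
a_t(x)=a(t,\lambda t-x),\qquad v_t(x)=\lambda-x/t .
\]
Let $Z\in(0,\infty)$ be the limit of the derivative martingale of the one-dimensional BBM (Section \ref{s.Z}). Let the \emph{marks} $Z_i$ be independent copies of $Z$, independent of $\theta$. Our criteria involve the measures
\begin{equation}\label{Lambda}
\Lambda_t=\sum_iZ_i\,a_t(x_i)\,\delta_{v_t(x_i)},\qquad
\bL_t=\sum_ih(a_t(x_i))\,\delta_{v_t(x_i)},
\end{equation}
and the maximal weight $A_t=\sup_ia_t(x_i)$. For the measures \eqref{Lambda} we use weak convergence in law. Thus $\Lambda_t\Rightarrow\Lambda$ means that $\Lambda$ is a.s.\ finite and that $\E e^{-\ip g{\Lambda_t}}\to\E e^{-\ip g\Lambda}$ for all $g\in C_b^+(\R^d)$.

\subsection{Heuristics.}
A particle at $x$ is felt near the origin at time $t$ if one of its descendants travels with velocity $v_t(x)$. When this is unlikely, its probability turns out to be of order $h(a_t(x))$. Velocities with $|v|<\sqrt2$ have exponentially large weights and flood the origin. Moreover, for fixed $s$ and uniformly for bounded $|x|/t$,
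\begin{equation}\label{timeshift}
\frac{a_{t+s}(x)}{a_t(x)}\sim e^{s\kappa(v_t(x))},\qquad\text{where }\kappa(v)=1+\frac{|v|^2}2-\lambda\cdot v .
\end{equation}
So only the velocities in
\[
\Sigma=\{v:\ \kappa(v)=0,\ |v|\ge\sqrt2\}=\{v:\ |v-\lambda|^2=|\lambda|^2-2,\ |v|\ge\sqrt2\}
\]
can sustain an equilibrium. This set is empty if $|\lambda|<\sqrt2$. It is a single point if $|\lambda|=\sqrt2$, or if $d=1$ and $|\lambda|>\sqrt2$. In all other cases it is a closed spherical cap of dimension $d-1$. We call $\Sigma\cap\{|v|=\sqrt2\}$ the \emph{rim}. A particle with weight of order one has its front passing through the origin. Its contribution is then randomised by its derivative martingale, which explains the marks.

\subsection{Main results.}
For $f\in C_c^+(\R^d)$ let
\begin{equation}\label{udef}
u_f(t,y)=1-\E\exp\Big(-\sum_{k\le n(t)}f(\chi_k(t)-y)\Big),\qquad
C_f(v)=\lim_{t\to\infty}\frac{u_f(t,tv)}{h(a(t,tv))}.
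\end{equation}
We will show that the limit exists and is continuous on $\{|v|\ge\sqrt2\}$. We will also show that for each finite measure $m$ on $\Sigma$ there is a point process $\cE_m$ with
\begin{equation}\label{Em}
\E e^{-\ip f{\cE_m}}=e^{-\ip{C_f}m},\qquad f\in C_c^+(\R^d).
\end{equation}
If $\Lambda$ is a finite random measure on $\Sigma$, then $\cE_\Lambda$ denotes the corresponding mixture.

\begin{theorem}\label{t.fixed}
A point process is a fixed point if and only if it has the law of $\cE_\Lambda$ for some finite random measure $\Lambda$ on $\Sigma$. The law of $\Lambda$ is unique. In particular, the extremal fixed points are exactly the $\cE_m$.
\end{theorem}

We describe the domains of attraction first for deterministic $\theta$, where time can be eliminated. For $|\lambda|\ge\sqrt2$ let $c=\sqrt{|\lambda|^2-2}$, and for $|x|\ge1$ let
\[
b(x)=\begin{cases}|x|^{-d-2}e^{\lambda\cdot x}&\text{if }c=0,\\
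(c/|x|)^pe^{\lambda\cdot x-c|x|}&\text{if }c>0,\end{cases}
\qquad\quad \hat v(x)=\lambda-c\frac x{|x|}.
\]
Sums over $x\in\theta$ are taken with multiplicity.

\begin{theorem}\label{t.det}
Let $|\lambda|\ge\sqrt2$ and let $\theta$ be deterministic. Then $\theta_t$ converges if and only if $b(x)\to0$ as $|x|\to\infty$ along the atoms of $\theta$, and there is a finite measure $m$ such that the following holds as $R\to\infty$.
\begin{enumerate}
\item If $|\lambda|=\sqrt2$, then $m$ is carried by $\{\lambda\}$ and
\begin{equation}\label{crit}
\frac1R\sum_{x\in\theta,\ 1\le|x|\le R}|x|\,h(b(x))\longrightarrow\frac{m(\{\lambda\})}{2^{d/2}\,\Gamma(1+d/2)} .
\end{equation}
\item If $|\lambda|>\sqrt2$, then for every $\delta>0$, weakly,
\begin{equation}\label{super}
\frac{\sqrt{2\pi/c}}\delta\sum_{x\in\theta,\ R<|x|\le R+\delta\sqrt R}h(b(x))\,\delta_{\hat v(x)}\longrightarrow m .
\end{equation}
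\end{enumerate}
In this case $m$ is carried by $\Sigma$ and $\theta_t\Rightarrow\cE_m$.
\end{theorem}

For $d=1$, $\lambda=\sqrt2$ and $m=\delta_\lambda$, we have $|x|h(b(x))\sim e^{\sqrt2x}/|x|$ as $x\to-\infty$, and the limit in \eqref{crit} is $\sqrt{2/\pi}$. This is the deterministic criterion of \cite{CGS2}. Tauberian conditions on the line are also discussed in \cite{CCSZ}.

For random $\theta$, the marks can be dispensed with in the following cases.

\begin{theorem}\label{t.random}
Let $\theta$ be a point process and let $\Lambda$ be a finite random measure on $\Sigma$.
\begin{enumerate}
\item Suppose that $d=1$, or that $\Lambda$ a.s.\ gives no mass to the rim. Then $\theta_t\Rightarrow\cE_\Lambda$ if and only if $\bL_t\Rightarrow\Lambda$.
\item Suppose that $\Lambda=m$ is deterministic. Then $\theta_t\Rightarrow\cE_m$ if and only if $\bL_t\Rightarrow m$ and $A_t\to0$ in probability.
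\end{enumerate}
\end{theorem}

\begin{remark}
When $d=1$, it follows (see Lemma \ref{l.cap}) that $\theta_t$ converges if and only if the single random variable
\[
\int_\R h\big(t^{-3/2}e^{(1-\lambda^2/2)t+\lambda x-x^2/2t}\big)\,\theta(dx)
\]
converges in law to a finite limit. For binary branching this one condition is therefore equivalent to the three conditions of \cite{CCSZ}. For $\lambda=\sqrt2$ and $-x$ of order $\sqrt t$, the integrand is asymptotic to the one in \eqref{CGS}.
\end{remark}

All three theorems come from the next one, which is our main result. We say that $\theta_t$ is tight if $\ip f{\theta_t}$ is tight as $t\to\infty$ for each $f\in C_c^+(\R^d)$.

\begin{theorem}\label{t.main}
Let $d\ge1$ and $\lambda\in\R^d$, and let $\theta$ be any point process on $\R^d$.
\begin{enumerate}
\item $\theta_t$ converges to a point process if and only if $\Lambda_t$ converges to a finite random measure $\Lambda$. In this case $\Lambda$ is carried by $\Sigma$ and $\theta_t\Rightarrow\cE_\Lambda$.
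\item $\theta_t$ is tight if and only if $\bL_t(\R^d)$ is tight. In this case every subsequential limit of $\theta_t$ is a fixed point, and for $t_n\to\infty$ we have $\theta_{t_n}\Rightarrow\cE_\Lambda$ if and only if $\Lambda_{t_n}\Rightarrow\Lambda$.
\end{enumerate}
\end{theorem}

\begin{remark}
The moment condition in \eqref{moment} cannot be weakened in this statement, because $Z=0$ a.s.\ when it fails \cite{YR}. We do not look for the modified weights that such offspring laws would need.
\end{remark}

\subsection{Two applications.}
The first application gives a concrete construction of the basic fixed points.

\begin{corollary}\label{c.poisson}
Let $v\in\Sigma$, and let $\theta$ be a Poisson process with intensity $\varrho(x)e^{-v\cdot x}dx$, where
\[
\varrho(x)=\frac{2\sqrt2}{(2\pi)^{d/2}(|v|^2-2)}\quad\text{if }|v|>\sqrt2,\qquad
\varrho(x)=\frac{\sqrt2\,(-v\cdot x)_+}{(2\pi)^{d/2}}\quad\text{if }|v|=\sqrt2 .
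\]
Then $\theta_t\Rightarrow\cE_{\delta_v}$.
\end{corollary}

So for $|v|>\sqrt2$ the $\cE_{\delta_v}$ are Kabluchko's fixed points. For binary branching with $d=1$ and $v=\sqrt2$, comparison with \cite{ABK} gives $\cE_{\delta_v}=\tilde\cE_\infty$ in law. The second application shows that the marks are needed.

\begin{corollary}\label{c.sparse}
Let $d\ge2$ and $|\lambda|=\sqrt2$. There is a point process with only $O(\log R)$ atoms in the ball of radius $R$ such that $\theta_t\Rightarrow\cE_\Lambda$, with $\Lambda\ne0$ a.s. For this process $\bL_t$ does not converge to $\Lambda$.
\end{corollary}

In Section \ref{s.question} we also give a negative answer to a question from \cite{CGS2}.

\subsection{Idea of the proof.}
As in \cite{CGS2}, Laplace functionals reduce the problem to estimates on the FKPP solution $u_f$. We prove that
\[
1-u_f(t,y)\approx\E\exp\big(-C_f(y/t)\,a(t,y)\,Z\big)
\]
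uniformly, from the front to the large deviation regime (Theorem \ref{t.FKPP}). Parts of this range are known under stronger assumptions on the nonlinearity. See \cite{Bra,CR} for $d=1$ and \cite{Gar,Duc,RRR} for the front in $\R^d$. We need one estimate for the whole range, and we prove it from scratch.

We first work at distance at least $t^{1/10}$ ahead of the front, and then transport the result to the front by comparison with a travelling wave. This two-zone scheme is due to Nolen, Roquejoffre and Ryzhik \cite{NRR}. For the first zone we use Brownian time inversion, which turns the problem into one of boundary regularity for the heat equation outside the ball of radius $\sqrt2$. For the second we use Chauvin's stopping lines \cite{Cha}.

Velocities outside $\Sigma$ are then excluded by comparing different times, an idea taken from \cite{CGS1,CGS2,CCSZ}. The last step is to show that $\cE_\Lambda$ determines the law of $\Lambda$. This is not automatic, because $C_f$ is nonlinear in $f$ and $\Sigma$ may be a continuum.

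\subsection*{Organization of the paper.}
Section \ref{s.prelim} collects known facts, and Section \ref{s.FKPP} proves the FKPP estimate. Theorems \ref{t.fixed} and \ref{t.main} are proved in Section \ref{s.main}, and Theorems \ref{t.det} and \ref{t.random} in Section \ref{s.tauber}. Section \ref{s.app} contains the applications.

\subsection*{Notations.}
The total mass of a measure $\mu$ is $|\mu|$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ denote bounds up to constant factors, and $\sim$ means that the ratio tends to $1$.

\section{Preliminaries}\label{s.prelim}

\subsection{Tightness.}
A family $(X_t)$ of $[0,\infty]$-valued random variables is \emph{tight} if $\lim_{M\to\infty}\limsup_{t\to\infty}\P(X_t>M)=0$. Equivalently, $\lim_{\eps\downarrow0}\liminf_{t\to\infty}\E e^{-\eps X_t}=1$. We use the standard compactness criteria for random measures \cite[Chapter 4]{Kal}. A tight family of point processes has subsequential limits. So does a family of random measures whose total masses are tight and whose mass outside a fixed compact set tends to $0$ in probability.

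\subsection{BBM and the FKPP equation.}
By McKean's representation \cite{McK}, $u=u_f$ is a classical solution for $t>0$ of
\begin{equation}\label{FKPP}
\partial_tu=\tfrac12\Delta u+u(1-k(u)),\qquad k(u)=\frac\beta u\,\E\big[(1-u)^L-1+Lu\big],
\end{equation}
with initial datum $\varphi(y)=1-e^{-f(-y)}$. The function $k$ is nondecreasing with values in $[0,1]$, and $k(u)\le\beta\,\E[L\min(1,Lu)]$. Hence, by \eqref{moment}, the nonincreasing function $j(w)=k(e^{-w})$ satisfies
\begin{equation}\label{j}
\int_0^\infty w\,j(w)\,dw<\infty .
\end{equation}
If $P_t$ is the heat semigroup, then
\begin{equation}\label{gauss}
P_t\varphi\le u_f(t,\cdot)\le e^tP_t\varphi .
\end{equation}
If $f$ is radial and nonincreasing in $|x|$, then so is $u_f(t,\cdot)$. Indeed, this class of functions is preserved by $P_t$, and hence by Picard iteration in
\[
u(t)=e^{-\beta t}P_t\varphi+\int_0^t\beta e^{-\beta s}P_s\big[1-\E(1-u(t-s))^L\big]\,ds .
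\]

Finally, stop each line of descent when it first hits a given closed subset of space-time, or at a fixed time $T<t$ if it has not done so. Let $(s_l,z_l)$ be the stopped particles. Then every $[0,1]$-valued solution $u$ of \eqref{FKPP} satisfies \cite{Cha}
\begin{equation}\label{line}
1-u(t,y)=\E\prod_l\big(1-u(t-s_l,y-z_l)\big).
\end{equation}

\subsection{The derivative martingale.}\label{s.Z}
For a unit vector $e$ let
\[
Z=\lim_{t\to\infty}\sum_{k\le n(t)}(\sqrt2t-\chi_k(t)\cdot e)\,e^{-\sqrt2(\sqrt2t-\chi_k(t)\cdot e)} .
\]
Its law does not depend on $e$ or $d$. Put $\omega(q)=1-\E e^{-qZ}$ and $\ell(q)=-\log\E e^{-qZ}$.

\begin{proposition}[\cite{LS,Kyp,YR,BIM}]\label{p.Z}
Under \eqref{moment}, the limit $Z$ exists and lies in $(0,\infty)$ a.s. For every $q>0$, the function $(t,y)\mapsto\omega(qe^{-\sqrt2(y\cdot e-\sqrt2t)})$ solves \eqref{FKPP}. Moreover $\omega(q)\sim q\log(1/q)/\sqrt2$ as $q\downarrow0$.
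\end{proposition}

The last assertion is the Laplace transform version of $\E[Z;Z\le x]\sim\log x/\sqrt2$, which is proved in \cite{BIM}.

The functions $\omega$, $\ell$ and $h$ are increasing, and $\omega$ and $\ell$ are concave. As $q\to\infty$, $\omega(q)\to1$ and $\ell(q),h(q)\to\infty$. We will use the following consequences freely. First, $\omega\le\ell\lesssim h$ on $(0,\infty)$, and $\omega\asymp\ell\asymp h$ on bounded intervals. Second, as $q\downarrow0$, locally uniformly in $\alpha\in(0,\infty)$,
\begin{equation}\label{rv}
\omega(\alpha q)\sim\ell(\alpha q)\sim h(\alpha q)\sim\alpha h(q).
\end{equation}
Third, directly from the definition of $h$, for all $q>0$,
\begin{equation}\label{hb}
h(\alpha q)\lesssim h(\alpha)h(q)\quad\text{for all }\alpha>0,\qquad h(\alpha q)\lesssim\sqrt\alpha\,h(q)\quad\text{for bounded }\alpha .
\end{equation}

\section{A uniform estimate for the FKPP equation}\label{s.FKPP}

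\begin{theorem}\label{t.FKPP}
Let $f\in C_c^+(\R^d)$ with $f\ne0$. There is a continuous function $C_f:\{|v|\ge\sqrt2\}\to(0,\infty)$ such that the following holds whenever $t_n\to\infty$.
\begin{enumerate}
\item[(a)] If $a(t_n,y_n)$ is bounded and $y_n/t_n\to v$, then $|v|\ge\sqrt2$ and
\[
u_f(t_n,y_n)\sim\omega\big(C_f(v)\,a(t_n,y_n)\big).
\]
\item[(b)] If $a(t_n,y_n)\to\infty$, then $u_f(t_n,y_n)\to1$.
\item[(c)] We have $C_{f(\cdot-z)}(v)=e^{-v\cdot z}C_f(v)$, and $C_{\eps f}\to0$ locally uniformly as $\eps\downarrow0$.
\end{enumerate}
\end{theorem}

By (a) and \eqref{rv}, $C_f$ is the limit in \eqref{udef}. In this section we fix $f$ and $K\ge4$, and we put $\gamma=19/20$ and $\rho(v)=|v|-\sqrt2$. Constants may depend on $f$, $K$, $d$ and the law of $L$.

\subsection{Time inversion.}
Define $H=H_f$ by
\[
u_f(t,y)=t\,a(t,y)\,H(1/t,\,y/t).
\]
In the variables $\tau=1/t$ and $v=y/t$, equation \eqref{FKPP} becomes
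\begin{equation}\label{Heq}
\big(\partial_\tau+\tfrac12\Delta\big)H=QH,\qquad Q(\tau,v)=\tau^{-2}k\big(u_f(1/\tau,v/\tau)\big)\ge0 .
\end{equation}
Note that $t\,a(t,y)=\tau^{d/2}\exp(-\rho(v)(|v|+\sqrt2)/2\tau)$. For $\eps\in(0,1]$, the bounds \eqref{gauss} and $u\le1$ give respectively
\begin{equation}\label{Hb}
H_{\eps f}\lesssim\eps\quad\text{if }|v|\le K,\qquad\quad
H_{\eps f}\lesssim\tau^2\quad\text{if }\rho(v)=-\tau^\gamma\text{ and }\tau\le\tfrac14 .
\end{equation}
By the first of these, $u_f(1/\tau,v/\tau)\lesssim\tau^{d/2}e^{-\rho(v)/\tau}$ for $\sqrt2\le|v|\le K$. So we can fix $\tau_*\in(0,1/4]$ such that
\begin{equation}\label{Qb}
Q(\tau,v)\le\tau^{-2}j(\rho(v)/\tau)\qquad\text{for }\sqrt2\le|v|\le K,\ \tau\le\tau_* .
\end{equation}

\subsection{Brownian motion near the critical sphere.}
Let $(V_\tau)_{\tau\ge\tau_0}$ be a Brownian motion with $V_{\tau_0}=v$, where $0<\tau_0<\tau_*$ and $\sqrt2\le|v|<K$. Put $\rho_\tau=\rho(V_\tau)$ and $\xi_\tau=\rho_\tau+\tau^\gamma$, and write $\rho_0,\xi_0$ for their initial values. Let $\sigma$ be the first time at which $\xi_\tau=0$, $|V_\tau|=K$ or $\tau=\tau_*$. Let $\zeta$ be the exit time of $V$ from the annulus $D=\{\sqrt2<|v|<K\}$.

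\begin{lemma}\label{l.sub}
The process $\xi_{\tau\wedge\sigma}$ is a submartingale and $\E\xi_\sigma\lesssim\xi_0$. Moreover, for $\tau_1\in(\tau_0,\tau_*]$,
\[
\E(\sigma\wedge\tau_1)^\gamma\lesssim\tau_0^\gamma+\xi_0\,\tau_1^{\gamma-1/2}.
\]
\end{lemma}

\begin{proof}
Before $\sigma$ we have $|V|\ge1$. So $\xi$ is a linear Brownian motion plus the drift $\frac{d-1}{2|V_\tau|}+\gamma\tau^{\gamma-1}$, which is nonnegative and $\lesssim\tau^{\gamma-1}$. Let $M(\tau)=\E\xi_{\sigma\wedge\tau}$ and $r=\sqrt{\tau-\tau_0}$. We claim that
\begin{equation}\label{surv}
\P(\sigma>\tau)\le2M(\tau)/r .
\end{equation}
This is trivial if $\xi_0\ge r$. Otherwise, let $\sigma'$ be the minimum of $\sigma$, $\tau$ and the hitting time of $r$ by $\xi$. Then $\P(\xi_{\sigma'}=r)\le M(\tau)/r$. Also $\xi_s^2-s$ is a submartingale up to $\sigma'$, so
\[
r^2\,\P(\sigma'=\tau)\le\E(\sigma'-\tau_0)\le\E\xi_{\sigma'}^2\le rM(\tau).
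\]
This proves \eqref{surv}. It follows that
\[
M(\tau)\le\xi_0+C\int_{\tau_0}^\tau(s-\tau_0)^{\gamma-3/2}M(s)\,ds .
\]
The kernel is integrable because $\gamma>1/2$, so Gronwall's lemma gives $M\lesssim\xi_0$. The last bound follows from \eqref{surv} and the identity $\E(\sigma\wedge\tau_1)^\gamma=\tau_0^\gamma+\int_{\tau_0}^{\tau_1}\gamma s^{\gamma-1}\P(\sigma>s)\,ds$.
\end{proof}

\begin{lemma}\label{l.bessel}
Let $\rho_0>0$, and let $R$ be a three-dimensional Bessel process with $R_{\tau_0}=\rho_0$. For $\tau\le\tau_*$ and every nonnegative functional $\Phi$ of the path on $[\tau_0,\tau]$,
\begin{equation}\label{htr}
\E\big[\Phi(\rho_\cdot)\,\rho_\tau;\ \zeta>\tau\big]\asymp\rho_0\,\E\Big[\Phi(R);\ \max_{[\tau_0,\tau]}R<K-\sqrt2\Big].
\end{equation}
Moreover, for every nonincreasing $J\ge0$,
\begin{equation}\label{green}
\E\int_{\tau_0}^\infty\tau^{-2}J(R_\tau/\tau)\,d\tau\le8\int_0^\infty wJ(w)\,dw .
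\end{equation}
\end{lemma}

\begin{proof}
On $\{\zeta>\tau\}$, the law of $|V|$ has density
\[
\Big(\frac{|V_\tau|}{|v|}\Big)^{(d-1)/2}\exp\Big(-\frac{(d-1)(d-3)}8\int_{\tau_0}^\tau|V_s|^{-2}ds\Big)\asymp1
\]
with respect to that of a linear Brownian motion. Doob's transform then gives \eqref{htr}.

Next, $R_\tau$ stochastically dominates $N\sqrt{\tau-\tau_0}$, where $N$ is the norm of a standard Gaussian vector in $\R^3$. Note that $\E N^{-2}=1$. With $s=1/\tau$ and $t=1/\tau_0$, the left side of \eqref{green} is at most
\[
\E\int_0^tJ\big(N\sqrt{s(t-s)/t}\big)\,ds\le2\,\E\int_0^\infty J\big(N\sqrt{s/2}\big)\,ds=8\int_0^\infty wJ(w)\,dw .\qedhere
\]
\end{proof}

\subsection{Ahead of the front.}

\begin{lemma}\label{l.two}
Let $\tau_0\le\tau_*$ and $\eps\in(0,1]$. Then
\begin{align*}
H_{\eps f}(\tau_0,v)&\lesssim\sqrt\eps\,(\rho(v)+\tau_0^\gamma)&&\text{for }\sqrt2\le|v|\le K,\\
H_f(\tau_0,v)&\gtrsim\rho(v)&&\text{for }\sqrt2\le|v|\le K-1 .
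\end{align*}
\end{lemma}

\begin{proof}
The cases $\tau_0=\tau_*$ and $|v|=K$ follow from \eqref{Hb} and the positivity of $H$, so we exclude them.

By \eqref{Heq}, $H_{\eps f}(\tau_0,v)\le\E H_{\eps f}(\sigma,V_\sigma)$. By \eqref{Hb}, $H_{\eps f}(\sigma,V_\sigma)$ is $\lesssim\eps\xi_\sigma$ if $|V_\sigma|=K$. In the other two cases it is $\lesssim\min(\eps,\sigma^2)\le\sqrt\eps\,\sigma^\gamma$. Lemma \ref{l.sub} now gives the upper bound.

For the lower bound, $H(\tau_*,\cdot)$ is positive and continuous. The Feynman--Kac formula, \eqref{Qb} and \eqref{htr} give
\[
H(\tau_0,v)\gtrsim\E\Big[\rho_{\tau_*}e^{-\int_{\tau_0}^{\tau_*}Q(\tau,V_\tau)d\tau};\ \zeta>\tau_*\Big]
\gtrsim\rho_0\,\E\Big[e^{-I};\ \max_{[\tau_0,\tau_*]}R<K-\sqrt2\Big],
\]
where $I=\int_{\tau_0}^{\tau_*}\tau^{-2}j(R_\tau/\tau)\,d\tau$. The last event has probability bounded below, since $|v|\le K-1$. By \eqref{green} and \eqref{j}, $\E I\lesssim1$. Markov's inequality shows that the last expectation is bounded below.
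\end{proof}

\begin{proposition}\label{p.outer}
There is a continuous function $C_f>0$ on $\{\sqrt2\le|v|\le K-1\}$ such that, as $t\to\infty$,
\[
u_f(t,y)\sim\omega\big(C_f(y/t)\,a(t,y)\big)\qquad\text{uniformly for }\sqrt2t+\tfrac12t^{1/10}\le|y|\le(K-1)t .
\]
Moreover $C_{\eps f}\lesssim\sqrt\eps$ for $\eps\in(0,1]$.
\end{proposition}

\begin{proof}
Fix $\tau_1\in(0,\tau_*)$, and extend $H$ by $0$ to times $\tau\le0$. For $\tau_0\in(-\infty,\tau_1)$ and $v\in D$ let
\[
G(\tau_0,v)=\E\big[H(\zeta\wedge\tau_1,V_{\zeta\wedge\tau_1});\ |V_{\zeta\wedge\tau_1}|>\sqrt2\big].
\]
This is a bounded solution of $(\partial_\tau+\frac12\Delta)G=0$ in $(-\infty,\tau_1)\times D$ which vanishes continuously on the inner sphere. By boundary regularity for the heat equation, it is smooth up to that sphere. Hence $G/\rho$ extends continuously to $[0,\tau_1/2]\times\mathcal A$, where $\mathcal A=\{\sqrt2\le|v|\le K-1\}$. Let $g_{\tau_1}$ be its value at time $0$.

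For $\tau_0>0$, Lemmas \ref{l.two} and \ref{l.sub} give $G(\tau_0,v)\lesssim\E\xi_{\zeta\wedge\tau_1}\le\E\xi_\sigma\lesssim\xi_0$. Here and below the constants do not depend on $\tau_1$.

Now let $0<\tau_0<\tau_1$ and $\rho_0>\tau_0^\gamma$. Let $\zeta'$ be the first time at which $\rho_\tau=\tau^\gamma$, $|V_\tau|=K$ or $\tau=\tau_1$. On the outer sphere and at time $\tau_1$, give $G$ its boundary values $H$. By \eqref{Heq} and the strong Markov property,
\[
(H-G)(\tau_0,v)=\E\,(H-G)(\zeta',V_{\zeta'})-\E\int_{\tau_0}^{\zeta'}(QH)(\tau,V_\tau)\,d\tau .
\]
The difference $H-G$ vanishes at the exit point unless $\rho_{\zeta'}=(\zeta')^\gamma$. In that case both functions are $\lesssim(\zeta')^\gamma\le(\sigma\wedge\tau_1)^\gamma$. By Lemma \ref{l.sub}, the first term is $O(\tau_0^\gamma+\rho_0\tau_1^{\gamma-1/2})$.

Before $\zeta'$ we have $H\lesssim\rho_\tau$ and $\rho_\tau/\tau\ge\tau_1^{\gamma-1}$. By \eqref{Qb}, $QH\lesssim\rho_\tau\tau^{-2}J(\rho_\tau/\tau)$ with $J(w)=j(w\vee\tau_1^{\gamma-1})$. By Lemma \ref{l.bessel}, the second term is $O(\rho_0\int_0^\infty wJ(w)\,dw)$. This integral tends to $0$ as $\tau_1\downarrow0$, by \eqref{j} and dominated convergence.

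Since $\gamma>9/10$, we conclude that
\[
\limsup_{\tau_0\downarrow0}\ \sup\Big\{\Big|\frac{H(\tau_0,v)}{\rho(v)}-g_{\tau_1}(v)\Big|:\ v\in\mathcal A,\ \rho(v)\ge\tfrac12\tau_0^{9/10}\Big\}\le\delta(\tau_1),
\]
where $\delta(\tau_1)\to0$ as $\tau_1\downarrow0$. So the continuous functions $g_{\tau_1}$ are uniformly Cauchy on $\mathcal A$ as $\tau_1\downarrow0$. Their limit $D_f$ is continuous, and $H/\rho-D_f\to0$ uniformly in the indicated range. Lemma \ref{l.two} gives $D_f\gtrsim1$ and $D_{\eps f}\lesssim\sqrt\eps$.

In the original variables this reads $u_f(t,y)\sim D_f(v)\,w\,a(t,y)$, with $v=y/t$ and $w=|y|-\sqrt2t\ge\frac12t^{1/10}$. In this range
\[
\log\frac1{a(t,y)}=p\log t+\frac{|v|+\sqrt2}2\,w\sim\frac{|v|+\sqrt2}2\,w .
\]
By \eqref{rv}, the proposition holds with $C_f(v)=2\sqrt2D_f(v)/(|v|+\sqrt2)$.
\end{proof}

As $K$ is arbitrary, this defines $C_f$ on $\{|v|\ge\sqrt2\}$.

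\subsection{Proof of Theorem \ref{t.FKPP}.}
\emph{Part (a).} We drop the index $n$. Put $w=|y|-\sqrt2t$, $r=t^{1/10}$ and $T=r^4$. Since $a(t,y)$ is bounded, $w\ge-O(\log t)$, and in particular $|v|\ge\sqrt2$. By Proposition \ref{p.outer} and passing to subsequences, we may assume that $-r\le w<r$. Then $a(t,y)\sim t^{-p}e^{-\sqrt2w}$.

Let $e=y/|y|$. To a particle located at $z$ at time $s$ assign the value $W=w+\sqrt2s-z\cdot e$. Stop each line of descent when $W=r$, or at time $T$. Let $\mathcal G$ be the event that all stopped particles $(s_l,z_l)$ have $W=r$ and $|z_l|\le4dT$. We claim that, for large $t$,
\begin{equation}\label{good}
\P(\mathcal G^c)\le e^{-2r}.
\end{equation}
This follows from three bounds.
\begin{itemize}
\item The sum of $e^{-\sqrt2W}$ over all particles is a martingale. So some particle reaches $W=-3r$ with probability at most $e^{-\sqrt2(w+3r)}\le e^{-2\sqrt2r}$.
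\item By the many-to-one formula and Girsanov's theorem, the expected number of particles whose value stays in $(-3r,r)$ up to time $T$ is $\lesssim e^{2\sqrt2r}e^{-\pi^2T/32r^2}$.
\item Some particle leaves the ball of radius $4dT$ before time $T$ with probability $\lesssim e^{T-8T}$.
\end{itemize}

On $\mathcal G$, uniformly in $l$,
\[
|y-z_l|-\sqrt2(t-s_l)=r+O(T^2/t)=r+o(1),\qquad\frac{y-z_l}{t-s_l}\to v .
\]
Hence $a(t-s_l,y-z_l)\sim t^{-p}e^{-\sqrt2r}$. Fix $\eps\in(0,1)$ and let $q_\pm=(1\pm\eps)C_f(v)t^{-p}$. By Proposition \ref{p.outer} and \eqref{rv}, for large $t$ we have on $\mathcal G$
\[
\omega(q_-e^{-\sqrt2r})\le u_f(t-s_l,y-z_l)\le\omega(q_+e^{-\sqrt2r})\qquad\text{for all }l .
\]
The two bounds are the values at $(t-s_l,y-z_l)$ of the planar waves of Proposition \ref{p.Z} with parameters $q_\pm$. Applying \eqref{line} to $u_f$ and to these waves, and using \eqref{good}, we get
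\[
\omega(q_-e^{-\sqrt2w})-e^{-2r}\le u_f(t,y)\le\omega(q_+e^{-\sqrt2w})+e^{-2r}.
\]
The main terms are $\gtrsim t^{-p}e^{-\sqrt2r}$, so the error $e^{-2r}$ is negligible. By concavity, $\omega((1+\eps)q)\le(1+\eps)\omega(q)$ and $\omega((1-\eps)q)\ge(1-\eps)\omega(q)$. Letting $\eps\downarrow0$ proves (a).

\emph{Part (b).} Choose $z$ and a nonzero radial nonincreasing $f_0\in C_c^+(\R^d)$ with $f\ge f_0(\cdot-z)$. Then $u_f(t,y)\ge u_{f_0}(t,y+z)$. Since $|y_n|\le\sqrt2t_n$ for large $n$, we also have $a(t_n,y_n+z)\to\infty$. Fix $A>0$ and a unit vector $e$, and let $y_n'$ be the positive multiple of $e$ with $a(t_n,y_n')=A$. Then $|y_n'|\ge|y_n+z|$ for large $n$. Radial monotonicity and (a) give $\liminf u_f(t_n,y_n)\ge\omega(C_{f_0}(\sqrt2e)A)$. Now let $A\to\infty$.

\emph{Part (c).} We have $u_{f(\cdot-z)}(t,y)=u_f(t,y+z)$ and $a(t,tv+z)/a(t,tv)\to e^{-v\cdot z}$. So the first claim follows from (a) and \eqref{rv}. The second is part of Proposition \ref{p.outer}.\qed

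\section{Proof of Theorems \ref{t.fixed} and \ref{t.main}}\label{s.main}

\subsection{A reduction by Laplace functionals.}
For $f\in C_c^+(\R^d)$ and $g\in C_b^+(\R^d)$ define the continuous functions
\[
f_t(x)=-\log\big(1-u_f(t,\lambda t-x)\big),\qquad g^t(x)=\ell\big(g(v_t(x))\,a_t(x)\big).
\]
Conditioning on $\theta$ gives
\begin{equation}\label{lap}
\E e^{-\ip f{\theta_t}}=\E e^{-\ip{f_t}\theta},\qquad\E e^{-\ip g{\Lambda_t}}=\E e^{-\ip{g^t}\theta}.
\end{equation}
By Jensen's inequality,
\begin{equation}\label{jensen}
(\eps f)_t\ge\eps f_t,\qquad(\eps g)^t\ge\eps g^t\qquad\text{for }\eps\in(0,1].
\end{equation}

Distant particles are controlled by doubling the time. By \eqref{gauss} there is $K_0=K_0(\lambda,d)\ge|\lambda|+4$ such that, for $f\ne0$, all large $t$ and $|x|\ge K_0t$,
\[
f_t(x)+h(a_t(x))\le e^{-2|x|^2/5t},\qquad\min\{f_{2t}(x),h(a_{2t}(x))\}\ge e^{-|x|^2/3t}.
\]
Therefore
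\begin{equation}\label{far}
f_t(x)+h(a_t(x))\le e^{-t}\min\{f_{2t}(x),h(a_{2t}(x))\}\qquad\text{for }|x|\ge K_0t .
\end{equation}
Let $\tilde C_f\in C_b^+(\R^d)$ agree with $C_f$ on the annulus $\{\sqrt2\le|v|\le|\lambda|+K_0\}$, which contains $\Sigma$, and have the same supremum as $C_f$ has there. By Theorem \ref{t.FKPP}(a), for every $A<\infty$, as $t\to\infty$,
\begin{equation}\label{near}
f_t(x)\sim(\tilde C_f)^t(x)\asymp h(a_t(x))\quad\text{uniformly on }\{|x|\le K_0t,\ a_t(x)\le A\}.
\end{equation}

\subsection{Tightness.}

\begin{proposition}\label{p.tight}
The following are equivalent: (i) $\theta_t$ is tight; (ii) $|\Lambda_t|$ is tight; (iii) $|\bL_t|$ is tight. If they hold, then $A_t$ is tight and, for every $f\in C_c^+(\R^d)$,
\begin{equation}\label{compare}
\E e^{-\ip f{\theta_t}}-\E e^{-\ip{\tilde C_f}{\Lambda_t}}\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Assume (i), and fix $f\ne0$. By \eqref{lap} and \eqref{jensen}, $\E e^{-\eps\ip{f_t}\theta}\ge\E e^{-\eps\ip f{\theta_t}}$, so $\ip{f_t}\theta$ is tight. By Theorem \ref{t.FKPP}(b), $A_t$ is tight. On $\{A_t\le A\}$, \eqref{near} and \eqref{far} give $|\bL_t|\lesssim\ip{f_t}\theta+\ip{f_{2t}}\theta$. This proves (iii).

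Assume (ii). In the same way, $\sum_i\ell(a_t(x_i))$ is tight. Hence $A_t$ is tight, and (iii) follows because $h\asymp\ell$ on bounded intervals.

Assume (iii). Then $A_t$ is tight. By \eqref{hb}, $\sum_i\ell(\eps a_t(x_i))\lesssim\sqrt\eps\,|\bL_t|$, which gives (ii). In $\ip{f_t}\theta-\ip{(\tilde C_f)^t}\theta$, the atoms with $|x|\le K_0t$ contribute $o(1)|\bL_t|$ on $\{A_t\le A\}$, by \eqref{near}. The other atoms contribute $O(e^{-t})|\bL_{2t}|$, by \eqref{far}. So the difference tends to $0$ in probability, and \eqref{compare} follows from \eqref{lap}. Finally, apply \eqref{compare} to $\eps f$. Since $\sup\tilde C_{\eps f}\to0$ as $\eps\downarrow0$, (ii) implies (i).
\end{proof}

\begin{lemma}\label{l.cap}
Suppose that $|\bL_t|$ is tight. For every open set $O\supset\Sigma$, both $\bL_t(O^c)$ and $\Lambda_t(O^c)$ tend to $0$ in probability. Consequently, every sequence $t_n\to\infty$ has a subsequence along which $\Lambda_t$ converges, and the limit is carried by $\Sigma$.
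\end{lemma}

\begin{proof}
Since $\ell\lesssim h$, it suffices to treat $\bL_t$. The complement of the ball $B=\{|v-\lambda|\le K_0\}$ has mass at most $e^{-t}|\bL_{2t}|$, by \eqref{far}. By compactness, for some $\delta>0$ the set $B\setminus O$ is covered by $\{|v|\le\sqrt2-\delta\}$ and $\{|\kappa|\ge\delta\}$.

Velocities in the first set have exponentially large weights. As $A_t$ is tight, this set has no mass with probability tending to $1$. For the second set, fix $s>0$. By \eqref{timeshift}, for large $t$, each $x$ with $v_t(x)\in B\cap\{|\kappa|\ge\delta\}$ satisfies $a_t(x)\le2e^{-s\delta}\max\{a_{t+s}(x),a_{t-s}(x)\}$. By \eqref{hb},
\[
\bL_t(B\cap\{|\kappa|\ge\delta\})\lesssim e^{-s\delta/2}\big(|\bL_{t+s}|+|\bL_{t-s}|\big),
\]
with a constant independent of $s$. Let $t\to\infty$ and then $s\to\infty$.
\end{proof}

\subsection{Construction of the fixed points.}

\begin{proposition}\label{p.exist}
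For every finite measure $m$ on $\Sigma$ there is a point process $\cE_m$ satisfying \eqref{Em}, and it is a fixed point.
\end{proposition}

\begin{proof}
Start from a Poisson process whose intensity is the image of the finite measure $m(dv)/h(a(t,tv))$ under $v\mapsto t(\lambda-v)$. Let $\Xi^t$ be the configuration at time $t$, and put $f_0=f$. For $s\ge0$, the Markov property gives
\[
-\log\E e^{-\ip{f_s}{\Xi^t}}=\int\frac{u_f(t+s,tv+\lambda s)}{h(a(t,tv))}\,m(dv).
\]
On $\Sigma$ we have $a(t,tv)\le t^{-p}$, and $a(t+s,tv+\lambda s)\sim a(t,tv)$ by \eqref{timeshift}. By Theorem \ref{t.FKPP}(a) and \eqref{rv}, the integrand tends to $C_f(v)$ uniformly. Hence
\begin{equation}\label{Xi}
\E e^{-\ip{f_s}{\Xi^t}}\to e^{-\ip{C_f}m}\qquad\text{for every }s\ge0 .
\end{equation}
Applied to $\eps f$, together with \eqref{jensen} and Theorem \ref{t.FKPP}(c), this shows that $\ip{f_s}{\Xi^t}$ is tight in $t$ for each $s$. Taking $s=0$, we see that $\Xi^t$ converges to a point process $\cE_m$ satisfying \eqref{Em}.

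Let $s>0$ and $f\ne0$. By \eqref{gauss}, $f_s(x)/f_{2s}(x)\to0$ as $|x|\to\infty$. Since $\ip{f_{2s}}{\Xi^t}$ is tight, vague convergence implies that $\ip{f_s}{\Xi^t}\to\ip{f_s}{\cE_m}$ in law. By \eqref{Xi}, $\E e^{-\ip{f_s}{\cE_m}}=e^{-\ip{C_f}m}$. By \eqref{lap}, this says that $\cE_m$ is a fixed point.
\end{proof}

By \eqref{Em}, the law of $\cE_m$ is continuous in $m$. So the mixtures $\cE_\Lambda$ are well defined, and they are fixed points. Combining \eqref{compare} with Lemma \ref{l.cap}, we obtain
\begin{equation}\label{transfer}
\theta_t\text{ tight and }\Lambda_{t_n}\Rightarrow\Lambda\quad\Longrightarrow\quad\Lambda\text{ is carried by }\Sigma\text{ and }\theta_{t_n}\Rightarrow\cE_\Lambda .
\end{equation}

\subsection{Recovering $\Lambda$ from $\cE_\Lambda$.}

\begin{proposition}\label{p.recover}
Let $\Lambda$ be a finite random measure on $\Sigma$ and let $\theta=\cE_\Lambda$. Then $\Lambda_t\Rightarrow\Lambda$. In particular, the law of $\cE_\Lambda$ determines the law of $\Lambda$.
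\end{proposition}

\begin{proof}
\emph{Step 1: $\Lambda=\delta_v$.} Since $\theta$ is a fixed point, $\theta_t$ is tight. Let $\Lambda'$ be a subsequential limit of $\Lambda_t$. By \eqref{transfer}, $\cE_{\Lambda'}$ and $\cE_{\delta_v}$ have the same law. Fix $f\ne0$. By Theorem \ref{t.FKPP}(c),
\begin{equation}\label{ident}
\E\exp\Big(-\int e^{-v'\cdot z}C_f(v')\,\Lambda'(dv')\Big)=\exp\big(-e^{-v\cdot z}C_f(v)\big)\qquad\text{for all }z\in\R^d .
\end{equation}
Suppose that $v\cdot z>0$, replace $z$ by $nz$, and let $n\to\infty$. The right side tends to $1$, so $\Lambda'(\{v':v'\cdot z\le0\})=0$ a.s. Letting $z$ range over rational vectors, we find that $\Lambda'$ is carried by the ray $\{\alpha v:\alpha\ge0\}$.

The roots of $\alpha\mapsto\kappa(\alpha v)$ are $1$ and $2/|v|^2$. The second root gives a point of norm $2/|v|$, which is less than $\sqrt2$ unless the two roots coincide. So the ray meets $\Sigma$ only at $v$, and $\Lambda'=Y\delta_v$ for some random variable $Y$. Now \eqref{ident} says that $\E e^{-qY}=e^{-q}$ for all $q>0$. Hence $Y=1$, and $\Lambda_t\Rightarrow\delta_v$.

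\emph{Step 2: general $\Lambda$.} For continuous $\phi\ge0$, define $C_\phi(v)=-\log\E e^{-\ip\phi{\cE_{\delta_v}}}$. By monotone convergence, \eqref{Em} extends to such $\phi$. So by \eqref{lap}, for $\theta=\cE_\Lambda$ and $g\in C_b^+(\R^d)$,
\begin{equation}\label{mix}
\E e^{-\ip g{\Lambda_t}}=\E\exp\big(-\ip{C_{g^t}}\Lambda\big).
\end{equation}
Step 1 says that $C_{g^t}(v)\to g(v)$ for each $v\in\Sigma$.

We claim that $\limsup_t\sup_\Sigma C_{g^t}<\infty$. Otherwise there are $t_n\to\infty$ and $v_n\in\Sigma$ with $C_{g^{t_n}}(v_n)\ge4^n$. Start the system from the fixed point $\cE_m$ with $m=\sum_n2^{-n}\delta_{v_n}$. Then \eqref{mix} gives $\E e^{-\ip g{\Lambda_{t_n}}}\le e^{-2^n}$. This contradicts the tightness of $|\Lambda_t|$ given by Proposition \ref{p.tight}.

Dominated convergence in \eqref{mix} now completes the proof.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of Theorem \ref{t.main}]
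The equivalence of the two tightness properties is Proposition \ref{p.tight}. Assume that they hold. If $\Lambda_{t_n}\Rightarrow\Lambda$, then $\theta_{t_n}\Rightarrow\cE_\Lambda$ by \eqref{transfer}. Conversely, let $\theta_{t_n}\Rightarrow\theta_\infty$. By Lemma \ref{l.cap} and \eqref{transfer}, every subsequence of $\Lambda_{t_n}$ has a limit point $\Lambda$, and $\theta_\infty$ has the law of $\cE_\Lambda$. By Proposition \ref{p.recover}, all these limit points have the same law, so $\Lambda_{t_n}$ converges. This proves (2).

Convergence of either $\theta_t$ or $\Lambda_t$ as $t\to\infty$ implies tightness. So (1) follows from (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fixed}]
If $\theta$ is a fixed point, then $\theta_t\Rightarrow\theta$, so $\theta$ has the law of some $\cE_\Lambda$ by Theorem \ref{t.main}. The converse and the uniqueness are Propositions \ref{p.exist} and \ref{p.recover}. The map from the law of $\Lambda$ to the law of $\cE_\Lambda$ is thus an affine bijection onto the fixed points. Hence the extremal fixed points correspond to deterministic $\Lambda$.
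\end{proof}

\section{A Tauberian argument and proofs of Theorems \ref{t.det} and \ref{t.random}}\label{s.tauber}

By \eqref{rv} and \eqref{hb}, $\ell(\alpha q)-\alpha h(q)=o(h(q))$ as $q\downarrow0$, uniformly for bounded $\alpha\ge0$. Suppose that $|\bL_t|$ is tight and that $A_t\to0$ in probability. Then $\ip{g^t}\theta-\ip g{\bL_t}\to0$ in probability. By \eqref{lap},
\begin{equation}\label{unmark}
\Lambda_t\Rightarrow\Lambda\quad\Longleftrightarrow\quad\bL_t\Rightarrow\Lambda .
\end{equation}

\subsection{Proof of Theorem \ref{t.random}.}
Each side of each equivalence implies that $|\bL_t|$ is tight. By Theorem \ref{t.main} and \eqref{unmark}, it suffices to prove that $A_t\to0$ in probability wherever this is not assumed. Fix $\eps>0$.

\emph{No mass on the rim.} If $a_t(x)>\eps$ and $t$ is large, then $|v_t(x)|\le\sqrt2$. This closed ball has zero $\Lambda$-mass. So its mass under whichever of $\Lambda_t$ and $\bL_t$ converges to $\Lambda$ tends to $0$ in probability. An atom $x_i$ of weight larger than $\eps$ would contribute at least $\eps Z_i$ or $h(\eps)$ to this mass. Hence $\P(A_t>\eps)\to0$.

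\emph{Dimension one.} The rim is empty unless $|\lambda|=\sqrt2$. By symmetry take $\lambda=\sqrt2$, so that $a_t(x)=t^{-3/2}e^{\sqrt2x-x^2/2t}$. By Lemma \ref{l.cap}, with probability tending to $1$, every atom with $a_t(x)>\eps$ has $0<x\le t$. On $\{A_t\le A\}$ this forces $x\le2\log t$ for large $t$. But then
\[
a_{\sqrt t}(x)\ge t^{3/4}e^{-x^2/2\sqrt t}\,a_t(x)\ge\eps t^{3/4}/2 .
\]
Since $A_t$ and $A_{\sqrt t}$ are tight, $\P(A_t>\eps)\to0$.

\emph{Deterministic limit.} Suppose that $\Lambda_t\Rightarrow m$, so that $|\Lambda_t|\to|m|$ in probability. As $Z$ is not constant, there is $\delta>0$ with $\sup_z\P(|Z-z|\le\delta)\le1-\delta$. On $\{A_t>\eps\}$, select an atom of weight larger than $\eps$, and condition on $\theta$ and on all the other marks. This gives
\[
\delta\,\P(A_t>\eps)\le\P\big(\big||\Lambda_t|-|m|\big|>\eps\delta\big)\to0 .\qquad\qed
\]

\subsection{The weights as a convolution kernel.}
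Let $|\lambda|\ge\sqrt2$. We have
\[
a_t(x)=t^{-p}e^{\lambda\cdot x-c|x|}e^{-(|x|-ct)^2/2t}.
\]
Define a new spatial scale $s(x)$, a new time scale $s_t$ and a kernel $\cK$ by
\begin{align*}
s(x)&=2\log|x|,&s_t&=\log t,&\cK(s)&=e^{ps-e^s/2}&&\text{if }c=0,\\
s(x)&=2\sqrt{c|x|},&s_t&=2c\sqrt t,&\cK(s)&=e^{-s^2/2}&&\text{if }c>0 .
\end{align*}
For $|x|\ge1$ and large $t$,
\begin{equation}\label{K1}
a_t(x)\lesssim b(x)\,e^{-|s(x)-s_t|}.
\end{equation}
Moreover, as $t\to\infty$, uniformly for bounded $|s(x)-s_t|$,
\begin{equation}\label{K2}
a_t(x)\sim b(x)\,\cK(s(x)-s_t),\qquad v_t(x)-\hat v(x)\to0 .
\end{equation}
Indeed, if $c=0$ then $a_t(x)=b(x)\cK(s(x)-s_t)$ exactly. If $c>0$, then with $s=s(x)$,
\[
\frac{a_t(x)}{b(x)}=\Big(\frac s{s_t}\Big)^{2p}\exp\Big(-\frac{(s-s_t)^2}8\Big(1+\frac s{s_t}\Big)^2\Big).
\]

The Fourier transform of $\cK$ is either $2^{p+i\xi}\Gamma(p+i\xi)$ or a Gaussian, so it has no real zeros. This lets us use Wiener's theorem where \cite{CGS2} uses that of Hardy, Littlewood and Karamata. We call a measure $\nu$ on $\R$ \emph{translation bounded} if $\sup_r\nu([r,r+1])<\infty$.

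\begin{lemma}\label{l.wiener}
Let $\nu\ge0$ be translation bounded and let $\alpha\ge0$.
\begin{enumerate}
\item If $\int\cK(s-r)\,\nu(ds)=\alpha\int\cK$ for all $r$, then $\nu=\alpha\,ds$.
\item As $r\to\infty$, $\int\cK(s-r)\,\nu(ds)\to\alpha\int\cK$ if and only if $\nu(r+\cdot)\to\alpha\,ds$ vaguely.
\end{enumerate}
\end{lemma}

\begin{proof}
By Wiener's theorem \cite{Wie}, the translates of $\cK$ span a dense subspace of $L^1(\R)$. The convolution of $\nu-\alpha\,ds$ with any continuous compactly supported function is bounded and orthogonal to these translates, so it vanishes. This proves (1). The measures $\nu(r+\cdot)$ are vaguely relatively compact, and $\cK(s)\lesssim e^{-|s|}$. So (2) follows by applying (1) to their limit points.
\end{proof}

\subsection{Proof of Theorem \ref{t.det}.}
Since $a_t(x)\to0$ for fixed $x$, we may discard the atoms with $|x|<1$. For $g\in C_b^+(\R^d)$ let
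\[
\nu_g=\sum_{x\in\theta}g(\hat v(x))\,h(b(x))\,\delta_{s(x)} .
\]
If $\theta_t$ converges, then $|\bL_t|$ is bounded for large $t$, so $\nu_1$ is translation bounded by \eqref{K2}. Conditions \eqref{crit} and \eqref{super} also imply this. We therefore assume it. Then $b$ is bounded on $\theta$, and $|\bL_t|$ is bounded for large $t$ by \eqref{K1} and \eqref{hb}.

\emph{Step 1: if $\theta_t$ converges, then $b(x)\to0$ along $\theta$.} Let $\Lambda$ be the limit of $\Lambda_t$. Suppose that there are atoms $x_n$ with $r_n=s(x_n)\to\infty$ and $\inf_nb(x_n)>0$. Along a subsequence, $\sum_{x\in\theta}\delta_{(s(x)-r_n,\,b(x))}$ converges vaguely on $\R\times(0,\infty)$ to a nonzero point measure $\sum_l\delta_{(s_l,b_l)}$. The measure $\sum_lh(b_l)\delta_{s_l}$ is translation bounded.

Fix $r\in\R$, define $t_n$ by $s_{t_n}=r_n+r$, and put $\alpha_l=b_l\cK(s_l-r)$. Then $\sum_lh(\alpha_l)<\infty$. For $q>0$,
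\[
-\log\E e^{-q|\Lambda|}=\lim_n\sum_{x\in\theta}\ell(q\,a_{t_n}(x)).
\]
Take $\delta>0$ different from all the $\alpha_l$. By \eqref{K1} and \eqref{K2}, the contribution of the atoms with $a_{t_n}(x)>\delta$ tends to $\sum_{\alpha_l>\delta}\ell(q\alpha_l)$. By \eqref{rv}, the other atoms contribute at most $2q|\bL_{t_n}|$ if $\delta$ is small enough in terms of $q$. Letting $\delta\downarrow0$, we get
\[
-\log\E e^{-q|\Lambda|}=\sum_l\ell(q\alpha_l)+O(q).
\]
Divide by $h(q)$ and let $q\downarrow0$. By \eqref{rv}, \eqref{hb} and dominated convergence, the right side tends to $\sum_l\alpha_l$. The left side does not depend on $r$, so $\sum_lb_l\cK(s_l-r)$ is constant in $r$. By Lemma \ref{l.wiener}(1), the nonzero atomic measure $\sum_lb_l\delta_{s_l}$ is a multiple of Lebesgue measure. This is absurd.

\emph{Step 2.} Assume now that $b(x)\to0$ along $\theta$. Then $A_t\to0$ by \eqref{K1}. By Theorem \ref{t.main} and \eqref{unmark}, $\theta_t$ converges if and only if the deterministic measures $\bL_t$ converge weakly to some $m$. In that case $m$ is carried by $\Sigma$ and the limit is $\cE_m$.

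Using \eqref{K2} and \eqref{rv} for bounded $|s(x)-s_t|$, and \eqref{K1} and \eqref{hb} for the remaining atoms, we get
\[
\ip g{\bL_t}=\int\cK(s-s_t)\,\nu_g(ds)+o(1).
\]
By Lemma \ref{l.wiener}(2), $\bL_t\to m$ if and only if, for all $g\in C_b^+(\R^d)$,
\begin{equation}\label{vague}
\nu_g(r+\cdot)\to\frac{\ip gm}{\int\cK}\,ds\qquad\text{vaguely as }r\to\infty .
\end{equation}

If $c>0$, then $\int\cK=\sqrt{2\pi}$. The shell $\{R<|x|\le R+\delta\sqrt R\}$ corresponds to an $s$-interval of length $\delta\sqrt c+o(1)$. So \eqref{vague} is equivalent to \eqref{super}.

If $c=0$, then $\hat v\equiv\lambda$ and $\int\cK=2^p\Gamma(p)$. For translation bounded $\nu$, the convergence $\nu(r+\cdot)\to\alpha\,ds$ is equivalent to $\int_{(-\infty,r]}e^{(s-r)/2}\nu(ds)\to2\alpha$. This is seen by considering the distribution functions of $e^{s/2}\nu(r+ds)$. With $r=2\log R$, we obtain \eqref{crit}.\qed

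\section{Applications and further discussion}\label{s.app}

\subsection{Proof of Corollary \ref{c.poisson}.}
By Campbell's formula,
\[
-\log\E e^{-\ip g{\Lambda_t}}=\int\omega\big(g(v_t(x))a_t(x)\big)\,\varrho(x)e^{-v\cdot x}\,dx .
\]
Substitute $x=(\lambda-v)t-\sqrt t\,N$. Since $\kappa(v)=0$,
\[
a_t(x)e^{-v\cdot x}=t^{-p}e^{-|N|^2/2},\qquad-v\cdot x=\tfrac12(|v|^2-2)\,t+\sqrt t\,v\cdot N .
\]
Viewing $N$ as a standard Gaussian vector, the integral equals
\[
(2\pi)^{d/2}\,\E\Big[\frac{\varrho(x)}t\,\frac{\omega(g(v+N/\sqrt t)\,a_t(x))}{a_t(x)}\Big].
\]
The second fraction is $\lesssim\log(2+1/a_t(x))$. When $a_t(x)\to0$, it equals $(g(v)+o(1))\log(1/a_t(x))/\sqrt2$. Also $\log(1/a_t(x))=-v\cdot x+p\log t+|N|^2/2$.

By dominated convergence the limit is $g(v)$ in both cases. For $|v|=\sqrt2$ we use $\E[(v\cdot N)_+^2]=1$. So $\Lambda_t\Rightarrow\delta_v$, and Theorem \ref{t.main} applies.\qed

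\subsection{Proof of Corollary \ref{c.sparse}.}
Let $U$ be uniform on $[0,1]$. For all large $n$ choose $x_n$ with
\[
|x_n|^2=e^{n+U},\qquad\lambda\cdot x_n=(d+2)\log|x_n| .
\]
This is possible because $d\ge2$. Let $\theta=\sum_n\delta_{x_n}$, which has $O(\log R)$ atoms in the ball of radius $R$.

We have $b(x_n)=1$, and hence $a_t(x_n)=\cK(n+U-\log t)$. The law of the set $\mathbb Z+U$ is translation invariant. Together with \eqref{K1} and \eqref{K2}, this gives
\[
\Lambda_t\Rightarrow\Lambda=\Big(\sum_{n\in\mathbb Z}Z_n\,\cK(n+U)\Big)\delta_\lambda .
\]
The series converges a.s., because $\sum_n\ell(\cK(n+U))<\infty$. By Theorem \ref{t.main}, $\theta_t\Rightarrow\cE_\Lambda$. Finally, $|\bL_t|$ is bounded by a deterministic constant, whereas $|\Lambda|$ is unbounded since $\E Z=\infty$.\qed

\subsection{A question of Chen, Garban and Shekhar.}\label{s.question}
Question 1 in the arXiv version of \cite{CGS2} asks whether \eqref{CGS} implies the convergence in probability, or at least the tightness, of
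\[
Y_t=\frac1t\int_{-\infty}^0e^{\sqrt2x-x^2/2t}\,\theta(dx).
\]
The question is posed for configurations with a rightmost particle and with $\log_+\theta([-r,-r+1])=o(r^2)$.

\begin{proposition}
There is such a point process on $\R$ for which \eqref{CGS} holds and $Y_t$ is not tight.
\end{proposition}

\begin{proof}
Start from a deterministic configuration in this class satisfying \eqref{CGS}. Let $t_n=\exp(100^n)$, let $J_n$ be uniform on $\{1,\dots,n\}$, and put $\eps_n=10^{-J_n}$ and $y_n=t_n^{(1-\eps_n)/2}$. For each $n$, add a pile of $\lceil nt_ne^{\sqrt2y_n}\rceil$ particles at $-y_n$. The growth condition still holds, and $Y_{t_n}\ge ne^{-1/2}$.

At time $t=t_n^\alpha\ge1$, the $n$-th pile adds at most
\[
2n\,t_n^{(3-\eps_n-3\alpha)/2}\exp\big(-t_n^{1-\eps_n-\alpha}/2\big)
\]
to the left side of \eqref{CGS}. For fixed $n$, this tends to $0$ as $t\to\infty$. Note that $t_n^{\eps_n}\ge\exp(10^n)$. So, unless $\alpha\in(1-2\eps_n,1-\eps_n/4)$, the contribution is bounded by the $n$-th term of a fixed summable sequence.

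The $n$ possible exceptional intervals are disjoint subsets of $(4/5,1)$. Hence, for given $t$, at most one index $n$ can be exceptional, and it is so with probability at most $1/n$. This index tends to infinity with $t$. Therefore the total contribution of the piles tends to $0$ in probability, and \eqref{CGS} is preserved.
\end{proof}

\end{document}
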